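\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}

\title{Local Networks without Grid Bias for Wasserstein-1-Type Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in every dimension the nearest-neighbour edges of the integer grid can be weighted so that graph distance and Euclidean distance differ by at most an additive constant. In the plane the weights are given by a closed formula. In higher dimensions the result settles a problem left open by Burago and Ivanov. An analogous theorem holds for point clouds on any closed Riemannian manifold. Consequently the Wasserstein-1 metric and all its unbalanced extensions in the sense of Schmitzer and Wirth have local network discretizations whose error is of the order of the mesh width, which is optimal.
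\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}
The Wasserstein-1 metric $W_1$ is cheap to compute because it can be described by local constraints. Schmitzer and Wirth \cite{SW} introduced a large family of discrepancies between measures of different mass that share this property. On a compact path metric space $(\Omega,d)$ these read
\begin{multline}\label{eq:W}
W(\rho_0,\rho_1)=\sup\Big\{\int_\Omega h_0(\alpha)\dd\rho_0+\int_\Omega h_1(\beta)\dd\rho_1\ \Big|\\
\alpha,\beta\text{ are 1-Lipschitz},\ (\alpha(x),\beta(x))\in B\text{ for all }x\in\Omega\Big\}
\end{multline}
with concave functions $h_0,h_1$ and a convex set $B$.

The simplest discretization imposes the Lipschitz constraints only between neighbouring pixels. For $W_1$ this gives a minimum cost flow problem on the pixel grid \cite{LO}, to which combinatorial solvers apply. However, it changes the metric. With four neighbours and equal weights one obtains the $\ell^1$ ground distance. Any fixed stencil with periodic weights gives a polyhedral norm in the limit \cite{Fr}, so the bias does not vanish under refinement. The usual remedies are larger stencils \cite{BGV,BK}, or finite difference constraints on the Euclidean norm of the gradient, which give up the network structure. Both are compared in \cite[Sec.~4--5]{SW}.

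We show that the bias can be removed by the choice of edge weights alone, leaving an error of a bounded number of pixels over arbitrarily long distances.

\subsection{Overview: Old and new network discretizations}
For a graph with edge weights $w$ let $d_w$ be the shortest path distance. Since $W_1(\delta_x,\delta_y)=d(x,y)$, the question is how well $d_w$ can approximate $d$ on a graph with short edges and bounded degree.

This question has a history in metric geometry. Pach, Pollack, and Spencer \cite{PPS} found unweighted graphs on $\Z^2$ with arbitrarily small relative error and asked whether the error can be bounded. Sublinear error is achieved by the pinwheel tiling \cite{RS}, and the Euclidean ball occurs as a limit shape in stationary first passage percolation \cite{HM}. For the weighted four-neighbour grid, Cai et al.\ \cite{Squishy} obtained the error $O(|x-y|^{8/9})$.

The closest work is that of Burago and Ivanov \cite{BI}. They call a graph uniform if its degrees are bounded and its weights lie between two positive constants. They approximate the Euclidean plane with bounded error by a uniform graph, which is glued from overlaid lattices, and they also treat Gromov hyperbolic spaces. The case of $\R^n$ with $n\geq3$ is left open there, and we are not aware of a later solution. Our first result covers all dimensions and needs only the nearest-neighbour grid.

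\begin{theorem}[Grids]\label{thm:grid}
For every $n\geq2$ there is a constant $C$ with the following property. Let $V=\Z^n$ or $V=\{0,\ldots,N\}^n$. The nearest-neighbour edges of $V$ have weights $w\in(0,C]$ such that
\[
\big|\,d_w(x,y)-|x-y|\,\big|\leq C\qquad\text{for all }x,y\in V.
\]
For $n\geq3$ the weights are at least $1/C$. For $n=2$ they are given by \eqref{eq:weights}.
\end{theorem}

Neither flatness nor a lattice structure is essential. A set $V\subset\Omega$ is called $\varepsilon$-dense if every point of $\Omega$ is within distance $\varepsilon$ of $V$.

\begin{theorem}[Manifolds]\label{thm:manifold}
Let $(\Omega,d)$ be a closed connected smooth Riemannian manifold of dimension $n\geq2$. There are constants $\kappa,C$ with the following property. Let $\varepsilon>0$, let $V\subset\Omega$ be finite and $\varepsilon$-dense, and join the points of $V$ at distance at most $\kappa\varepsilon$. These edges have weights $w\in[\varepsilon/C,C\varepsilon]$ such that
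\[
|d_w(x,y)-d(x,y)|\leq C\varepsilon\qquad\text{for all }x,y\in V.
\]
\end{theorem}

If $V$ is also $\varepsilon$-separated, the degrees are bounded. Thus, for example, round spheres of all radii $R\geq1$ are approximated by uniform graphs with constants independent of $R$.

To return to transport, take the graph of Theorem~\ref{thm:manifold}, or take $\Omega=[0,1]^n$ with the grid and weights of Theorem~\ref{thm:grid} scaled by $\varepsilon=1/N$. Let $F:\Omega\to V$ be a measurable nearest point map and put
\begin{multline}\label{eq:Weps}
W^\varepsilon(\rho_0,\rho_1)=\sup\Big\{\int_Vh_0(\alpha)\dd F_\sharp\rho_0+\int_Vh_1(\beta)\dd F_\sharp\rho_1\ \Big|\ (\alpha,\beta):V\to B,\\
|\alpha(x)-\alpha(y)|,\,|\beta(x)-\beta(y)|\leq w(xy)\text{ for all edges }xy\Big\}.
\end{multline}

\begin{theorem}[Wasserstein-1-type discrepancies]\label{thm:transport}
Let $(h_0,h_1,B)$ be admissible (see Section~\ref{sec:notation}). For all finite nonnegative measures $\rho_0,\rho_1$ on $\Omega$, either $W$ and $W^\varepsilon$ are both infinite or
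\[
|W^\varepsilon(\rho_0,\rho_1)-W(\rho_0,\rho_1)|\leq C\varepsilon\,\big(\rho_0(\Omega)+\rho_1(\Omega)+W(\rho_0,\rho_1)\big).
\]
Here $C$ depends only on $\Omega$ and $(h_0,h_1,B)$.
\end{theorem}

\subsection{Contributions}
We take three ideas from \cite{BI}. These are layered graphs whose weights depend only on the layer and the step, their analysis by Legendre duality and equidistribution, and the gluing of several graphs by expensive edges. The following ingredients are added.
\begin{itemize}
\item In the plane we superpose two layered systems of weights on the \emph{same} edges. Each system is a discrete gradient along the shortest paths of the other, so the two do not interfere.
\item We represent the Euclidean Hamiltonian, locally and exactly, as an average of piecewise linear convex functions with finitely many integer slopes.
\item We arrange these functions in a sequence all of whose partial sums stay at bounded distance from the corresponding multiple of the average.
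\item On a manifold of size $R$ we combine flat networks of size $R^{2/3}$ with thin networks that follow the geodesic flow. The long edges of the latter are deformed so that only boundedly many pass through any unit ball.
\end{itemize}
Section~\ref{sec:plane} treats the planar grid and can be read on its own. Sections~\ref{sec:euclid}, \ref{sec:manifold}, and \ref{sec:transport} complete the proofs of Theorems~\ref{thm:grid}, \ref{thm:manifold}, and \ref{thm:transport}, respectively.

\subsection{Setting and notation}\label{sec:notation}
\begin{itemize}
\item Graphs are simple and undirected. Vertices in different components have infinite distance.
\item The constants $c,C>0$, and those implicit in $O(\cdot)$, may change from line to line. They depend only on the dimension, the manifold, and the data fixed in the statement at hand. They never depend on $N$, $\varepsilon$, or the scale $R$ used below.
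\item We write $H^*$ for the Legendre--Fenchel conjugate of $H$, and $F_\sharp\rho$ for the push-forward of $\rho$.
\item The Huber function is $q_a(t)=t^2/2$ for $|t|\leq a$ and $q_a(t)=a|t|-a^2/2$ otherwise. It satisfies $q_a(t)\leq t^2/2$.
\item As in \cite{SW}, $(h_0,h_1,B)$ is admissible if $B$ is the intersection of $\{\alpha\leq h_{01}(-\beta)\}$ with the closure of $\{h_0>-\infty\}\times\{h_1>-\infty\}$. Here $h_0,h_1,h_{01}:\R\to[-\infty,\infty)$ are concave, upper semi-continuous, and nondecreasing, with value $0$ and derivative $1$ at the origin.
\end{itemize}
We use two standard combinatorial tools, for which see also \cite{AS}.
\begin{itemize}
\item \emph{Beck--Fiala theorem} \cite{BF}. For finitely many vectors $v_i\in\R^M$ with $\|v_i\|_1\leq1$ there are signs $\sigma_i=\pm1$ with $\|\sum_i\sigma_iv_i\|_\infty\leq2$.
\item \emph{Lov\'asz local lemma.} Consider finitely many events, each of probability at most $p$ and determined by some members of a family of independent random variables. If each event shares variables with at most $k$ others and $3p(k+1)\leq1$, then with positive probability none of them occurs.
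\end{itemize}

\section{The planar grid}\label{sec:plane}
Let $\|t\|$ be the distance from $t$ to $\Z$, and define
\[
b(s)=\frac{u}{\sqrt{2+2u^2}}\qquad\text{with }u=4\|\sqrt2\,s\|-1.
\]
To the edge of $\Z^2$ with midpoint $(x_1,x_2)$ we give the weight
\begin{equation}\label{eq:weights}
w=\begin{cases}1+b(x_1+x_2)+b(x_1-x_2)&\text{if the edge is horizontal,}\\
1-b(x_1+x_2)-b(x_1-x_2)&\text{if the edge is vertical.}\end{cases}
\end{equation}
The arguments of $b$ lie in $\frac12+\Z$, where $|b|<\frac12$. Hence $0<w<2$. The following is the kind of equidistribution estimate on which \cite{BI} rests.

\begin{lemma}[Bounded sums]\label{lem:fourier}
For all $t\in[-\frac12,\frac12]$ and all finite sets $I$ of consecutive elements of $\frac12+\Z$,
\[
\sum_{s\in I}\big(1-|t-b(s)|\big)=|I|\sqrt{\tfrac12-t^2}+O(1).
\]
In particular, the choice $t=\frac12$ gives $\sum_{s\in I}b(s)=O(1)$.
\end{lemma}
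\begin{proof}
Let $f(\theta)=|t-b(\theta/\sqrt2)|$, which is 1-periodic. If $\theta$ is uniform on $[0,1]$, then $u$ is uniform on $[-1,1]$. The $t$-derivative of $\int_0^1f$ is therefore the value of $u$ at which $b=t$, namely $t/\sqrt{1/2-t^2}$. At $t=\frac12$ the integral is $\frac12$. Thus $\int_0^1f=1-\sqrt{1/2-t^2}$.

The function $f$ is Lipschitz and the variation of $f'$ is bounded uniformly in $t$, so its Fourier coefficients are $O(j^{-2})$. Summing geometric series bounds the error in the lemma by $C\sum_{j\geq1}j^{-2}\|\sqrt2j\|^{-1}$. Since $\|\sqrt2j\|\geq c/j$, the points $\sqrt2j$ with $2^r\leq j<2^{r+1}$ are $c2^{-r}$-separated modulo $1$ from each other and from $0$. They contribute at most $C(r+1)2^{-r}$, and the series converges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid} for $n=2$]
The weights are invariant under $(x_1,x_2)\mapsto(x_1,-x_2)$. After this reflection and an exchange of $x$ and $y$, if necessary, we have $y-x=(k_1,k_2)$ with $k_1,k_2\geq0$.

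For $|t|\leq\frac12$ let $P_t,G:\Z\to\R$ vanish at $0$ and have the increments $1-|t-b(s)|$ and $b(s)$, respectively, from $s-\frac12$ to $s+\frac12$. Put
\[
\alpha_t(i,j)=t(i-j)+P_t(i+j)+G(i-j).
\]
Lemma~\ref{lem:fourier} gives $\alpha_t(z)=\xi_t\cdot z+O(1)$, where $\xi_t=t(1,-1)+\sqrt{1/2-t^2}\,(1,1)$ runs through all unit vectors of the closed first quadrant.

Consider an edge with midpoint $(x_1,x_2)$, and write $b=b(x_1+x_2)$ and $b'=b(x_1-x_2)$. Let $\Delta$ be the increment of $\alpha_t$ along the edge, taken to the right or upwards. Then
\[
\begin{array}{lll}
\text{horizontal:}&w-\Delta=2(b-t)_+,\quad&w+\Delta=2\big(1+b'+\min(b,t)\big),\\[2pt]
\text{vertical:}&w-\Delta=2(t-b)_+,&w+\Delta=2\big(1-b'-\max(b,t)\big).
\end{array}
\]
All four numbers are nonnegative, so $\alpha_t$ is 1-Lipschitz for $d_w$. Choosing $\xi_t$ parallel to $y-x$ gives $d_w(x,y)\geq|x-y|-C$.

A monotone path from $x$ to $y$ meets each of $k_1+k_2$ consecutive values $s=x_1+x_2\in\frac12+\Z$ once. Make the horizontal steps at those $k_1$ values where $b(s)$ is smallest. Then there is $t\in[-\frac12,\frac12]$ with $b\leq t$ on all horizontal steps and $b\geq t$ on all vertical steps. Thus $w=\Delta$ along the path, and its length is $\alpha_t(y)-\alpha_t(x)\leq|x-y|+C$. The path stays in the rectangle spanned by $x$ and $y$, so finite grids are covered as well.
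\end{proof}

\begin{remark}[Optimality]\label{rem:optimal}
Let $E$ be the maximal error for any choice of weights on a nearest-neighbour grid. A shortest path from $0$ to $e_1+e_2$ passes through a neighbour of $0$. Hence $\sqrt2+E\geq2-2E$, that is, $E\geq(2-\sqrt2)/3$. Testing with Dirac masses shows that the order $\varepsilon$ in Theorem~\ref{thm:transport} cannot be improved.
\end{remark}

\section{Euclidean space of arbitrary dimension}\label{sec:euclid}

\subsection{Networks}
It is convenient to construct abstract graphs first and to place them in the grid afterwards.

\begin{definition}[Network]
Let $(X,d)$ be a metric space and $A\geq1$. An \emph{$A$-network} in $X$ is a weighted graph $\Gamma$ with a position map $\pi$ from its vertices to $X$, subject to the following conditions. The degrees are at most $A$, the weights lie in $[1/A,A]$, at most $A$ vertices have their position in any unit ball, and
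\begin{equation}\label{eq:noshortcut}
d(\pi v,\pi v')\leq d_\Gamma(v,v')+A\qquad\text{for all vertices }v,v'.
\end{equation}
The network \emph{serves} $(x,y)\in X^2$ if there are vertices $v,v'$ with
\[
d(x,\pi v)\leq A,\qquad d(y,\pi v')\leq A,\qquad d_\Gamma(v,v')\leq d(x,y)+A.
\]
It is \emph{complete} if any $x,y\in X$ are linked by points $x=x_0,\ldots,x_j=y$ with $j\leq A$ such that all consecutive pairs are served and $\sum_id(x_i,x_{i+1})\leq d(x,y)+A$.
\end{definition}

A network need not be connected. By \eqref{eq:noshortcut}, adjacent vertices have positions at distance at most $2A$. The properties above persist, with a larger $A$, if positions are moved by bounded amounts or edges are subdivided evenly into boundedly many parts. They also persist if metric and weights are multiplied by a fixed factor.

\begin{lemma}[Gluing]\label{lem:glue}
Let $G$ be a graph on an $A$-dense set $V\subset X$. Assume that adjacent vertices have distance at most $A$, and that any $x,y\in V$ are joined by a path of at most $A(1+d(x,y))$ edges. Suppose that $G$ contains a complete $A$-network as a subgraph, with $\pi$ the inclusion. Give all remaining edges the weight $2A$. Then $|d_w-d|\leq C(A)$ on $V\times V$.
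\end{lemma}
\begin{proof}
A path with $j$ edges outside the network contains at most $j+1$ maximal paths within it. Each of the latter underestimates the distance between its ends by at most $A$, and each of the $j$ edges overestimates it by at least $A$. Hence $d\leq d_w+A$. For the converse, concatenate the at most $A$ network paths provided by completeness, bridging each gap by a bounded number of edges.
\end{proof}

\subsection{Layered graphs}
From now on $m=n-1$. For $k\in\Z$ let $S_k\subset\Z^m$ be a nonempty set of steps with costs $c_k:S_k\to\R$, and assume $|s|,|c_k(s)|\leq A$ for all $s\in S_k$. The associated \emph{layered graph} has the vertex set $\Z\times\Z^m$ and an edge of cost $c_k(s)$ between $(k,z)$ and $(k+1,z+s)$. Costs may be negative, since a large constant will be added to obtain the weights. Define the Hamiltonians
\[
H_k(p)=\max_{s\in S_k}\big(p\cdot s-c_k(s)\big),\qquad H_{ab}=\sum_{a\leq k<b}H_k .
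\]

\begin{lemma}[Duality]\label{lem:layers}
Let $a\leq b$ and $z_0\in\Z^m$.
\begin{enumerate}
\item[(i)] For every path from $(a,z_0)$ to $(b,z_1)$ with $b-a+j$ edges there is $z$ with $|z|\leq A(b-a)$ and $|z_1-z_0-z|\leq Aj$ such that the path costs at least $H_{ab}^*(z)-Aj$.
\item[(ii)] If $y\in\R^m$ and $H_{ab}^*(y)<\infty$, there is a path with $b-a$ edges from $(a,z_0)$ to some $(b,z_1)$ with $|z_1-z_0-y|\leq2mA$ that costs at most $H_{ab}^*(y)+2mA$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For each $a\leq k<b$ select one step $s_k$ of the path from layer $k$ to layer $k+1$, and let $z=\sum s_k$. Then $\sum c_k(s_k)\geq p\cdot z-H_{ab}(p)$ for all $p$. Each of the other $j$ edges changes cost and displacement by at most $A$.

(ii) By linear programming duality, $H_{ab}^*(y)$ is the minimum of $\sum_{k,s}\lambda_k(s)c_k(s)$ over probability vectors $\lambda_k$ on $S_k$ with $\sum_{k,s}\lambda_k(s)s=y$. A basic optimal solution has at most $b-a+m$ nonzero entries, so all but $m$ of the $\lambda_k$ are point masses. Replace the others by arbitrary point masses. (This is the Shapley--Folkman argument.)
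\end{proof}

We therefore want $H_{ab}=(b-a)H+O(1)$ for a prescribed Hamiltonian $H$. The next two subsections achieve this.

\subsection{Balanced sequences}
The following proof uses dyadic boxes and repeated halving, which are standard in discrepancy theory \cite{Ma}. We only ever separate pairs of nearby points, and this makes the errors summable over all scales.

\begin{proposition}[Balanced sequences]\label{prop:balance}
Let $S$ be a finite set and $c:[0,1]^M\to\R^S$ be Lipschitz. For $z\in\R^S$ put $f(\omega,z)=\max_{s}(z_s-c_s(\omega))$ and $\bar f(z)=\int_{[0,1]^M}f(\omega,z)\dd\omega$. There is a sequence $(\omega_k)_{k\in\Z}$ with
\[
\sup_{a<b}\ \sup_{z\in\R^S}\ \Big|\sum_{a\leq k<b}\big(f(\omega_k,z)-\bar f(z)\big)\Big|<\infty.
\]
\end{proposition}
\begin{proof}
Fix an integer $K\geq2\sup|c|_\infty$. Adding a constant to all coordinates of $z$ does not change $f-\bar f$, so we may assume $\max_sz_s=0$. Coordinates below $-K$ can then be raised to $-K$. It thus suffices to treat $z\in[-K,0]^S$.

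\emph{Step 1: choice of signs.} Let $a^i,\tilde a^i\in[-K,K]^S$ for $i=1,\ldots,\nu$ satisfy $|a^i-\tilde a^i|_\infty\leq\delta$, where $\delta\geq1/\nu$. Put $g_i(z)=\max_s(z_s-a^i_s)-\max_s(z_s-\tilde a^i_s)$. We claim that there are signs with
\begin{equation}\label{eq:signs}
\sup_{z\in[-K,0]^S}\Big|\sum_i\sigma_ig_i(z)\Big|\leq C\delta\,(1+\log\nu)^{2|S|}.
\end{equation}
Let $r=1+\lceil2\log_2\nu\rceil$. Rounding $z$ to $2^{-r}\Z^S$ changes the sum by at most $\delta$, so we only consider such $z$.

Order $S$, and let $a^i(t)=a^i+t(\tilde a^i-a^i)$. Differentiation in $t$ gives
\[
g_i(z)=\sum_{s\in S}(\tilde a^i_s-a^i_s)\,\big|\{t\in[0,1]:s\text{ is the first maximizer of }z-a^i(t)\}\big|.
\]
The condition in braces says that $a^i_s(t)-a^i_{s'}(t)\leq z_s-z_{s'}$ for all $s'\neq s$, with strict inequality if $s'$ precedes $s$. Hence $g_i(z)=\sum_s\mu_{i,s}(O_s(z))$. Here $O_s(z)\subset\R^{|S|-1}$ is an orthant, and $\mu_{i,s}$ is a signed measure on $[-2K,2K]^{|S|-1}$ that does not depend on $z$ and has total variation at most $\delta$.

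For each $s$ consider the boxes whose sides are half-open dyadic intervals of lengths between $2^{-r}$ and $1$. We take them open on the right in the coordinates with strict inequality, and open on the left in the others. Every point lies in at most $(r+1)^{|S|}$ such boxes. On the support of the measures, $O_s(z)$ coincides with a disjoint union of at most $Cr^{|S|}$ of them.

The vector $v_i=(\mu_{i,s}(P))_{s,P}$, indexed by $s$ and the boxes $P$, therefore has $\|v_i\|_1\leq C\delta r^{|S|}$. The Beck--Fiala theorem gives signs for which every coordinate of $\sum_i\sigma_iv_i$ is at most $C\delta r^{|S|}$ in absolute value. Summing $Cr^{|S|}$ coordinates proves \eqref{eq:signs}.

\emph{Step 2: halving.} Bisect $[0,1]^M$ repeatedly, cycling through the coordinates. At level $j$ there are $2^j$ cells of equal volume and diameter at most $C2^{-j/M}$. A \emph{$j$-sample} $P$ consists of one point from each of these cells. Its error is the function $E(P)=\sum_{\omega\in P}(f(\omega,\cdot)-\bar f)$.

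Pair the points of $P$ that lie in sibling cells, and apply Step 1 to their images under $c$. This splits $P$ into two $(j-1)$-samples $P',P''$ with
\[
\|E(P')-E(P'')\|_\infty\leq\eta_j:=C2^{-j/M}j^{2|S|}.
\]
Since $E(P')+E(P'')=E(P)$, both have error at most $\frac12(\|E(P)\|_\infty+\eta_j)$.

Start from any $J$-sample, whose error is at most $C2^{J-J/M}$. Split it recursively down to single points, and list these in the order of the resulting binary tree. Every dyadic block of length $2^j$ in the list has error at most
\[
C2^{j-J/M}+\sum_{i>j}2^{j-i}\eta_i .
\]
An interval of length at most $2^{J/M}$ is a disjoint union of dyadic blocks, with at most two of each length. Its error is therefore at most $C+2\sum_i\eta_i$, which is finite and independent of $J$. Centre the lists at $0$ and take a termwise convergent subsequence as $J\to\infty$.
\end{proof}

\subsection{Representation of Hamiltonians}
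For $p\in\R^m$ we set $p_0=0$, and sums over $i<j$ run over $0\leq i<j\leq m$. Let
\[
Q(p)=\tfrac12\sum_{i<j}(p_i-p_j)^2 .
\]
We equip $\R^m$ with the Euclidean norm defined by $\frac12|x|^2=Q^*(x)$, and identify $\R^n$ isometrically with $\R\times\R^m$. The next proof recovers a density from a mixed derivative of an expected maximum, as is done in the theory of random utility \cite{McF}. The sum of Huber functions compensates for the negative part of this density.

\begin{proposition}[Exact representation]\label{prop:represent}
There are a finite set $S\subset\Z^m$ and constants $A,\delta_0>0$, depending only on $m$, with the following property. For every $f\in C_c^\infty((-3,3)^m)$ with $\|f\|_{C^{m+1}}\leq\delta_0$ there is a Lipschitz map $c:[0,1]^{m+1}\to[-A,A]^S$ such that
\[
\int\max_{s\in S}\big(p\cdot s-c_s(\omega)\big)\dd\omega=\sum_{i<j}q_6(p_i-p_j)+f(p)\qquad\text{for all }p\in\R^m.
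\]
\end{proposition}
\begin{proof}
Let $T(p)=\max(0,p_1,\ldots,p_m)$. Then $(\partial_1+\cdots+\partial_m)T=1-\prod_i1_{\{p_i<0\}}$, so the operator $(-1)^{m+1}\partial_1\cdots\partial_m(\partial_1+\cdots+\partial_m)$ maps $T$ to the Dirac mass at the origin. Consequently
\[
f=T*\partial_1g\qquad\text{with}\quad g=(-1)^{m+1}\partial_2\cdots\partial_m(\partial_1+\cdots+\partial_m)f.
\]
For small $\delta_0$ the map $a\mapsto a+6^mg(a)e_1$ is a diffeomorphism of $[-3,3]^m$. Let $\Phi$ be its inverse, and let $\theta$ be uniformly distributed on this cube. Then $\Phi(\theta)$ has the density $6^{-m}+\partial_1g$, and hence
\begin{equation}\label{eq:rep1}
f(p)=\E\,T(p-\Phi(\theta))-\E\,T(p-\theta).
\end{equation}

Next let $U(p)=\sum_{i<j}|p_i-p_j|$. If $p_{(0)}\leq\cdots\leq p_{(m)}$ are the sorted values of $p_0,\ldots,p_m$, then
\[
(U-T)(p)=\sum_{i=0}^m(2i-m)p_{(i)}-p_{(m)}.
\]
The coefficients are nondecreasing integers. By the rearrangement inequality, $U-T$ is a maximum of finitely many linear forms with integer coefficients.

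With $\theta_0=0$, each difference $\theta_i-\theta_j$ has an even density $\varrho_{ij}\leq\frac16$ supported in $[-6,6]$. Let $b_{ij}$ have the probability density $(1-2\varrho_{ij})/10$ on $[-6,6]$. Then
\begin{equation}\label{eq:rep2}
q_6(t)=\E|t-(\theta_i-\theta_j)|+5\,\E|t-b_{ij}|+\mathrm{const},
\end{equation}
because both sides are even and have the same second derivative. The density of $b_{ij}$ is at least $\frac1{15}$. We may therefore realize all $b_{ij}$ as Lipschitz functions of one further uniform variable.

By \eqref{eq:rep1} and \eqref{eq:rep2}, the desired function is the expectation of
\[
(U-T)(p-\theta)+T(p-\Phi(\theta))+5\sum_{i<j}|p_i-p_j-b_{ij}|+\mathrm{const}.
\]
Each summand is a maximum of affine functions of $p$. Their slopes form a fixed finite set of integer vectors, and their constant terms are uniformly bounded Lipschitz functions of the $m+1$ uniform variables. This form is preserved under addition.
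\end{proof}

\subsection{Construction of the grid weights}

\begin{proposition}[Euclidean networks]\label{prop:flat}
For every $n\geq2$ there is a $C$-network in $\R^n$ that serves all pairs. The same holds in $[0,r]^n$ for all $r\geq1$, with $C$ independent of $r$.
\end{proposition}
\begin{proof}
Let $\ell$ be a large constant and $L(v)=\sqrt{\ell^2+\ell|v|^2}-\ell$. Its conjugate is
\[
H(p)=\ell-\sqrt{\ell^2-2\ell Q(p)}
\]
for $2Q(p)\leq\ell$, and $H=\infty$ elsewhere. We have $H\geq Q$, and $H\to Q$ smoothly on bounded sets as $\ell\to\infty$. Fix $\chi\in C_c^\infty((-3,3)^m)$ with $0\leq\chi\leq1$ and $\chi=1$ near $0$. For large $\ell$, Proposition~\ref{prop:represent} represents the function
\[
\bar H(p)=\sum_{i<j}q_6(p_i-p_j)+\chi(p)\big(H(p)-Q(p)\big).
\]
In particular $\bar H$ is convex. Since $\bar H\leq H$ with equality near $0$, we have $\bar H^*\geq L$ with equality on a ball $\{|v|\leq v_0\}$.

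Apply Proposition~\ref{prop:balance} with $z_s=p\cdot s$, and put $S_k=S$ and $c_k(s)=c_s(\omega_k)$. With $\nu=b-a\geq1$ we obtain $|H_{ab}-\nu\bar H|\leq C$ on $\R^m$, and hence
\begin{equation}\label{eq:flatdual}
\nu\ell+H_{ab}^*(z)\geq|(\nu\ell,\sqrt\ell z)|-C,\qquad\text{with equality up to $O(1)$ if }|z|\leq v_0\nu.
\end{equation}
Place the vertex $(k,z)$ at $(k\ell,\sqrt\ell z)$, and give the edges the weights $\ell+c_k(s)$. The bound $A$ on steps and costs does not depend on $\ell$, so we may assume $\ell\geq A+A\sqrt\ell$.

By Lemma~\ref{lem:layers}(i) and \eqref{eq:flatdual}, a path with $\nu+j$ edges between layers $a$ and $b$ has weight at least $|(\nu\ell,\sqrt\ell z)|-C+j(\ell-A)$. Its ends are at distance at most $|(\nu\ell,\sqrt\ell z)|+jA\sqrt\ell$. Both bounds also hold for $\nu=0$, with $z=0$. This proves \eqref{eq:noshortcut}.

Now let $y-x=(t,\xi)$ with $|\xi|\leq v_0t/\sqrt\ell$. Start at a vertex near $x$, and apply Lemma~\ref{lem:layers}(ii) with $\nu=\lfloor t/\ell\rfloor+1$ and the displacement $\xi/\sqrt\ell$. By \eqref{eq:flatdual} the pair $(x,y)$ is served. Finitely many rotations of this cone of vectors $y-x$ cover $\R^n$, so a finite disjoint union of rotated networks serves all pairs.

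By \eqref{eq:noshortcut}, the paths that serve pairs in $[0,r]^n$ stay in a ball of radius $Cr$. Restrict the network to this ball, and fold the positions into $[0,r]^n$ by reflections in the faces. The folding map is 1-Lipschitz, fixes the cube, and has boundedly many sheets on the ball. All required properties are therefore preserved.
\end{proof}

It remains to draw this network in the grid. We use a simple layout in the spirit of Kolmogorov and Barzdin \cite{KB}.

\begin{proof}[Proof of Theorem~\ref{thm:grid} for $n\geq3$]
Take a network from Proposition~\ref{prop:flat}, and let $3\eta=1/C$ be its lower bound on the weights.

\emph{Reduction to degree three.} Replace each vertex of degree $k\geq1$ by $k$ paths $P_e$, one for each incident edge $e$. Each path has $k$ vertices and edges of weight $\eta/(4k)$, and all new vertices inherit the old position. Attach $e$ to the first vertex of $P_e$. For each pair $e\neq e'$ add an edge between $P_e$ and $P_{e'}$, using each of the other vertices once. Choose its weight so that the resulting route between the two first vertices has weight exactly $2\eta$.

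The added edges have weight at least $\frac32\eta$, so a route that uses two of them is longer than $2\eta$. If we now decrease each original weight by $2\eta$, distances in the network change only by $O(1)$.

\emph{Layout.} Assign to each edge the position of one of its ends. Colour all vertices and edges with colours $1,\ldots,\bar k$ so that any two of these objects within a large constant distance of each other have different colours. A bounded $\bar k$ suffices. Let $K=10(\bar k+1)$, and call the $n$th coordinate the height.

Put a vertex $v$ of colour $i$ at $\hat v=K\lfloor\pi v\rfloor+10i(1,\ldots,1)$. Join it in the direction $e_1$ to its \emph{ports} $\hat v-2e_1$, $\hat v$, $\hat v+2e_1$, and assign a different port to each incident edge. For an edge $vv'$ of colour $j$, draw vertical segments from its two ports to the hyperplane of height $K\lfloor(\pi v)_n\rfloor+10j$. Connect their ends within this hyperplane by a simple grid path whose inner vertices avoid $(2\Z)^{n-1}$. Since $n-1\geq2$, this is possible within the bounding box of the two $K$-cubes that contain $\hat v$ and $\hat v'$.

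Objects whose drawings could meet have different colours. Their horizontal parts thus have different heights modulo $K$. Vertical segments have even horizontal coordinates, so they miss the inner vertices of the connecting paths. Ports and vertical segments that belong to different nearby vertices are separated in the first coordinate modulo $K$. Hence the routes of the edges meet only at common ends.

Distribute $K$ times the weight of each edge evenly along its route, which has bounded length. We obtain a complete network that is a subgraph of $\Z^n$, and Lemma~\ref{lem:glue} applies.

For $V=\{0,\ldots,N\}^n$ start from $[0,r]^n$ with $r=\lfloor N/K\rfloor-1$. The layout then lies in $V$, and every point of $[0,N]^n$ is at bounded distance from $[0,Kr]^n$. For $N<2K$ unit weights suffice.
\end{proof}

\section{The Riemannian case}\label{sec:manifold}
Let $X$ be the manifold $\Omega$ with its distance multiplied by a large number $R$. We denote the rescaled distance again by $d$, and put
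\[
\ell=R^{2/3}.
\]
On balls of radius comparable to $\ell$, normal coordinates distort distances by $O(\ell^3/R^2)=O(1)$, so Euclidean networks can be used. Longer distances will be served by layered graphs with layers of thickness $\ell$. Their edges have bounded density on average, and we first show how to make this bound uniform.

\subsection{Spreading of long edges}
We apply the local lemma at a decreasing sequence of scales, following the idea of Leighton, Maggs, and Rao \cite{LMR}. For a map $\pi$ from a metric graph to $\R^n$, the \emph{load} of a set is the length of its preimage. Cubes are axis-parallel.

\begin{lemma}[Spreading]\label{lem:spread}
Let $n\geq2$, $A\geq1$, and $0<\eta\leq\frac14$. Let $\Gamma$ be a finite metric graph with degrees at most $A$ and all edges of length $\ell\geq1$. Let $\pi:\Gamma\to\R^n$ be continuous. Assume that on each edge $\pi$ is Lipschitz with $|\pi'-u|\leq\frac14$ for some unit vector $u$, and that every cube of side $\sqrt\ell$ has load at most $A\ell^{n/2}$.

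Then there is a continuous $e:\Gamma\to\R^n$ with $|e|\leq C\sqrt\ell$ and
\[
|e(t)-e(t')|\leq\min\big(\eta|t-t'|,\ C|t-t'|^{1/2}\big)\qquad\text{on each edge},
\]
such that every unit cube has load at most $C$ under $\pi+e$. The constant $C$ depends only on $n,A,\eta$.
\end{lemma}
\begin{proof}
Let $r_0=\sqrt\ell$ and $r_{i+1}=\sqrt{r_i}$. We add displacements $e_0,e_1,\ldots$ as long as $r_i\geq r_*$, where $r_*\geq4$ is a large constant. They will satisfy $|e_i|\leq Cr_i$ and $|e_i'|\leq C/r_i$. Since $r_{i+1}\leq r_i/2$, we have
\[
\sum_iC/r_i\leq\eta\qquad\text{and}\qquad\sum_i\min(r_i,\tau/r_i)\leq C\sqrt\tau\quad\text{for all }\tau>0.
\]
Thus $e=\sum e_i$ obeys the stated bounds. Moreover, the derivative of the current map always stays within $\frac12$ of $u$.

Before stage $i$, suppose that every cube of side $r=r_i$ has load at most $A_ir^n$, where $A_0=A$. For $i\geq1$ cut the edges into \emph{blocks} of length between $r^3$ and $2r^3$, and cut each block into $\lceil r\rceil$ equal \emph{slots}. For $i=0$ each edge is one block with one slot. Choose independently a uniform vector in $[0,r]^n$ for each endpoint of a block, and a uniform slot in each block. On a block, $e_i$ interpolates linearly between the two endpoint vectors within the chosen slot, and is constant on either side of it.

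A convex combination of two independent uniform vectors in $[0,r]^n$ has density at most $2^nr^{-n}$. At any point of $\Gamma$, the density of $e_i$ is therefore at most $\gamma_ir^{-n}1_{[0,r]^n}$, where $\gamma_0=2^n$ and $\gamma_i=1+2^n/r$ for $i\geq1$. By Fubini's theorem the expected new load of a set $P$ is at most $\gamma_iA_i|P|$.

Let $s=r_{i+1}$, and let $P$ be a cube of side $s+1$ whose lowest corner is in $\Z^n$. Each block contributes at most $Cs$ to the load of $P$. The blocks can be divided into boundedly many classes within which no two share an endpoint, and in each class the contributions are independent. Bernstein's inequality shows that the load of $P$ exceeds its mean by $A_is^{n-1/4}$ with probability at most
\[
C\exp(-cs^{n-3/2})\leq C\exp(-cr^{1/4}).
\]
Two such events share a random variable only if their cubes are within distance $Cr^3$. Each event thus shares variables with at most $Cr^{3n}$ others. For large $r_*$ the local lemma yields a choice for which none occurs.

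Every cube of side $s$ lies in one of the cubes $P$, so we may take
\[
A_{i+1}=A_i\big(\gamma_i(1+1/s)^n+s^{-1/4}\big).
\]
The product of these factors is bounded. When the process stops we have $1\leq r_i<r_*$, which gives the bound for unit cubes.
\end{proof}

\subsection{Networks along the geodesic flow}

\begin{proposition}[Riemannian networks]\label{prop:curved}
For all sufficiently large $R$ there is a complete $C$-network in $X$, with $C$ independent of $R$.
\end{proposition}
\begin{proof}
\emph{Step 1: short distances.} At each point $o$ of a maximal $\ell$-separated subset of $X$, take the part of the network of Proposition~\ref{prop:flat} within radius $10\ell$ and map it to $X$ by $\exp_o$. This changes distances by a factor $1+O(\ell^2/R^2)$, hence by $O(1)$. The balls have bounded overlap. The disjoint union of these graphs is therefore a $C$-network that serves all pairs at distance at most $\ell$.

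\emph{Step 2: coordinates.} In this step we work on the unscaled manifold. Fix $o\in\Omega$. For a unit vector $u\in T_o\Omega$ identify $u^\perp$ isometrically with $(\R^m,|\cdot|)$. Let $\Psi_u(t,x)$ be the point reached at time $t$ by the geodesic that leaves the hypersurface $\exp_o(u^\perp)$ at $\exp_ox$ with unit normal velocity, oriented by $u$.

For small $r>0$ all $\Psi_u$ are coordinate systems on $\{|t|,|x|\leq4r\}$, and they and their inverses have uniformly bounded derivatives. By the Gauss lemma the metric has the form $\mathrm dt^2+g_u(t,x)$. By decreasing $r$ we can make $g_u$ as close as we like to $|\cdot|^2$. Likewise, $D\Psi_u$ is as close as we like to an isometry when read in normal coordinates at $o$.

Let $t_u$ be the first coordinate of $\Psi_u^{-1}$. For $y$ in a small ball $B_o$ around $o$, the map $u\mapsto\nabla t_u(y)$ between unit spheres is uniformly Lipschitz and close to the identity. It has degree one and is therefore onto. We take $B_o$ so small that $|t|,|x|\leq r$ on it for all $u$.

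Choose a $\delta\ell^{-1/2}$-dense set $\mathcal U$ of $O(\ell^{m/2})$ unit vectors, where $\delta$ is a small constant fixed in Step 3. For every geodesic segment in $B_o$ there is $u\in\mathcal U$ such that its initial direction is within $C\delta\ell^{-1/2}$ of $\nabla t_u$. The curves $x=\mathrm{const}$ are geodesics, and geodesics depend on their initial data in a Lipschitz way. In these coordinates the whole segment is thus a graph $x(t)$ with
\begin{equation}\label{eq:slope}
|\dot x|\leq C\delta\ell^{-1/2},\qquad C\text{ independent of }\delta.
\end{equation}

Finitely many balls $B_o$ cover $\Omega$, and every minimizing geodesic splits into boundedly many segments that each lie in one of them. It therefore suffices to treat the minimizing segments in one ball $B_o$.

\emph{Step 3: tubes.} We now scale all coordinates by $R$. This preserves \eqref{eq:slope} and gives $|Dg_u|\leq C/R$. Fix $u\in\mathcal U$ and $x_0\in\ell\Z^m$ with $|x_0|\leq2rR$, and write $g(t)=g_u(t,x_0)$. A curve $x(t)$ on $[t_0,t_1]$ with $|\dot x|\leq C\ell^{-1/2}$ and $|x-x_0|\leq C\ell$ has the length element $1+\frac12g(t)(\dot x,\dot x)+O(\ell^{-2}+R^{-1})$. Hence
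\begin{equation}\label{eq:length}
\text{length}=t_1-t_0+\int_{t_0}^{t_1}\tfrac12g(t)(\dot x,\dot x)\dd t+O(1).
\end{equation}
A straight coordinate segment also shows that
\begin{equation}\label{eq:parabola}
d\big((t,x),(t',x')\big)\leq|t-t'|+C\,\frac{|x-x'|^2}{|t-t'|}.
\end{equation}

The squares $(p_i-p_j)^2$ form a basis of the quadratic forms on $\R^m$. The dual form of $g(t)$ is close to $2Q$, so it equals $\sum_{i<j}\lambda_{ij}(t)(p_i-p_j)^2$ with $\frac12\leq\lambda_{ij}\leq2$. Put $\Lambda_{ij}(k)=\ell^{-1}\int_0^{k\ell}\lambda_{ij}\dd t$ and
\[
L_{ab}(z)=\sup_p\Big(p\cdot z-\tfrac12\sum_{i<j}\big(\Lambda_{ij}(b)-\Lambda_{ij}(a)\big)(p_i-p_j)^2\Big).
\]
This is the minimum of the integral in \eqref{eq:length} over all curves on $[a\ell,b\ell]$ with displacement $\sqrt\ell z$. The minimizer is $\dot x=\ell^{-1/2}g(t)^{-1}p$, where $p$ attains the supremum and satisfies $|p|\leq C|z|/(b-a)$.

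For $\zeta$ uniform on $[-1,1]$ we have $\E|\tau-\zeta|-\frac12=q_1(\tau)$. By Proposition~\ref{prop:balance} there is a sequence $(\zeta_l)$ in $[-1,1]$ for which all interval sums of $|\tau-\zeta_l|-\frac12-q_1(\tau)$ are bounded uniformly in $\tau$. Define steps and costs by expanding
\[
H_k(p)=\sum_{i<j}\ \sum_{\Lambda_{ij}(k)\leq l<\Lambda_{ij}(k+1)}\big(|p_i-p_j-\zeta_l|-\tfrac12\big)
\]
as a maximum of affine functions. The steps are integer vectors, and steps and costs are bounded. Moreover,
\[
H_{ab}(p)=\sum_{i<j}\nu_{ij}\,q_1(p_i-p_j)+O(1),\qquad\big|\nu_{ij}-\big(\Lambda_{ij}(b)-\Lambda_{ij}(a)\big)\big|\leq1.
\]
Testing with the bounded maximizer in the definition of $L_{ab}$ gives
\begin{equation}\label{eq:tubelower}
H_{ab}^*(z)\geq L_{ab}(z)-C\qquad\text{if }|z|\leq C(b-a).
\end{equation}
If $b-a\geq4$, then $\nu_{ij}\geq(b-a)/4$. If in addition $|z|\leq v_0(b-a)$ with a small constant $v_0$, the concave function $p\cdot z-\sum\nu_{ij}q_1(p_i-p_j)$ has a critical point with all $|p_i-p_j|\leq1$. Therefore
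\begin{equation}\label{eq:tubeupper}
H_{ab}^*(z)\leq L_{ab}(z)+C\qquad\text{if }b-a\geq4\text{ and }|z|\leq v_0(b-a).
\end{equation}
We fix $\delta$ so that the constant $C\delta$ in \eqref{eq:slope} is at most $v_0$.

The \emph{tube} belonging to $(u,x_0)$ is the part of this layered graph with $|k|\ell\leq2rR$ and $|z|\leq K\sqrt\ell$, where $K$ is a large constant. We put $(k,z)$ at the coordinates $(k\ell,x_0+\sqrt\ell z)$, and draw edges as straight coordinate segments parametrized by $t$. A tube has $O(R/\ell)=O(\sqrt\ell)$ layers.

\emph{Step 4: positions and weights.} Read the disjoint union of all tubes in normal coordinates at $o$. For fixed $u$, a cube of side $\sqrt\ell$ meets boundedly many tubes and boundedly many edges of each. Every such edge contributes $O(\sqrt\ell)$ to the load. Summing over $\mathcal U$ bounds the load by $C\ell^{n/2}$. Apply Lemma~\ref{lem:spread} with a small $\eta$, and let $\tilde\pi$ be the displaced map.

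Write $(\tilde t,\tilde x)$ for the coordinates of $\tilde\pi$ in the system of the respective tube. They differ from $(t,x)$ by $O(\sqrt\ell)$. The coordinate changes have bounded first derivatives and second derivatives of order $1/R$. Along each edge we thus have
\begin{equation}\label{eq:displaced}
\tfrac12\leq\frac{\mathrm d\tilde t}{\mathrm dt}\leq2,\qquad|\tilde x(t)-\tilde x(t')|\leq C|t-t'|^{1/2}.
\end{equation}
Subdivide each edge into $\lceil\ell\rceil$ pieces of equal parameter length. A piece of an edge of cost $c_k(s)$ receives the weight $|\Delta\tilde t|+c_k(s)/\lceil\ell\rceil$, where $\Delta\tilde t$ is the increment of $\tilde t$ along the piece. These weights lie in $[\frac14,3]$. By the load bound, each unit ball contains boundedly many of the vertices.

\emph{Step 5: proof of \eqref{eq:noshortcut}.} For a path within one original edge the claim follows from \eqref{eq:parabola} and \eqref{eq:displaced}. Removing an initial and a final part of an edge, it thus suffices to consider a path between original vertices $v=(a,z_0)$ and $v'=(b,z_1)$ of one tube, with $a\leq b$. Let it consist of $b-a+j$ original edges. If $a=b$ and $j>0$, its weight is at least $j(\ell/2-C)$, while $d(\tilde\pi v,\tilde\pi v')\leq Cj\sqrt\ell$.

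Let $a<b$, and take $z$ from Lemma~\ref{lem:layers}(i). The path has $j/2$ backward edges, on each of which $\tilde t$ decreases by at least $\ell/2$. By \eqref{eq:tubelower} its weight is at least
\begin{equation}\label{eq:pathweight}
\tilde t(v')-\tilde t(v)+L_{ab}(z)-C+j(\ell/2-C).
\end{equation}
Let $y$ be the point obtained from $\tilde\pi v'$ by subtracting $\sqrt\ell(z_1-z_0-z)$ from its $x$-coordinate. Then $d(y,\tilde\pi v')\leq Cj\sqrt\ell$. Consider the minimizing curve for $L_{ab}(z)$ that starts at $(a\ell,x_0+\sqrt\ell z_0)$. Its ends are within $O(\sqrt\ell)$ of $\tilde\pi v$ and $y$. Remove a $t$-interval of length $\ell/3$ at both ends, and connect what remains to $\tilde\pi v$ and $y$ by coordinate segments. By \eqref{eq:length} and \eqref{eq:parabola},
\[
d(\tilde\pi v,\tilde\pi v')\leq\tilde t(v')-\tilde t(v)+L_{ab}(z)+C+Cj\sqrt\ell.
\]
For large $R$, comparison with \eqref{eq:pathweight} proves \eqref{eq:noshortcut}.

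\emph{Step 6: completeness.} Consider a minimizing segment in $B_o$ from $y$ to $y'$. If its length is at most $20\ell$, Step 1 applies. Otherwise write it as a graph $x(t)$ on $[t_0,t_1]$ that satisfies \eqref{eq:slope}, and choose $x_0$ with $|x(t)-x_0|\leq C\ell$ throughout. Pick layers $a,b$ with $a\ell-t_0$ and $t_1-b\ell$ in $[\ell,2\ell]$. Then $z=(x(b\ell)-x(a\ell))/\sqrt\ell$ satisfies the hypothesis of \eqref{eq:tubeupper}.

Let $v$ be the vertex of layer $a$ whose undisplaced position is closest to the segment. Lemma~\ref{lem:layers}(ii) gives a path from $v$ to a vertex $v'$ of layer $b$ at distance $O(\sqrt\ell)$ from the segment. This path has $O(\sqrt\ell)$ bounded steps, so it stays in the tube if $K$ is large enough. Hence
\[
d_\Gamma(v,v')\leq\tilde t(v')-\tilde t(v)+L_{ab}(z)+C.
\]
By \eqref{eq:parabola} we also have $d(y,\tilde\pi v)\leq\tilde t(v)-t_0+C$ and $d(\tilde\pi v',y')\leq t_1-\tilde t(v')+C$. The segment itself is a competitor for $L_{ab}(z)$, so \eqref{eq:length} yields
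\[
d(y,\tilde\pi v)+d_\Gamma(v,v')+d(\tilde\pi v',y')\leq t_1-t_0+L_{ab}(z)+C\leq d(y,y')+C.
\]
By the triangle inequality the pair $(\tilde\pi v,\tilde\pi v')$ is served. By \eqref{eq:noshortcut} the detour through these two points costs $O(1)$. The two end pieces have length $O(\ell)$ and split into boundedly many pairs served by Step 1. The disjoint union of all graphs constructed is therefore complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:manifold}]
Let $K$ be a large constant and $R=1/(K\varepsilon)$. If $R$ is too small for Proposition~\ref{prop:curved}, then $\varepsilon$ is bounded below. In that case take $\kappa$ so large that all points are joined, and give each edge the weight $\varepsilon$.

Otherwise take a complete network in $X$, in which $V$ is $1/K$-dense. Assign each network vertex to a nearest point of a maximal 1-separated subset of $X$. At most $C$ vertices are assigned to each such point, with $C$ independent of $K$. The open balls of radius $\frac12$ around these points are disjoint, and each contains at least $cK$ points of $V$. For large $K$ we can therefore move the network vertices by at most $2$ to distinct points of $V$.

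For a large constant $\kappa\geq3$, the network is then a subgraph of the graph in the theorem. Following a geodesic shows that any two points of $V$ are joined by a path of at most $C(1+d(x,y))$ edges. Apply Lemma~\ref{lem:glue} and scale back.
\end{proof}

\section{Wasserstein-1-type discrepancies}\label{sec:transport}
We use the model equivalence of Schmitzer and Wirth \cite[Sec.~2.3]{SW}. It associates with each admissible triple three integrands $\varphi_0,\varphi_{01},\varphi_1:[0,\infty)^2\to[0,\infty]$. These are convex, 1-homogeneous, and lower semi-continuous, and they vanish exactly on the diagonal. On every compact path metric space one has
\begin{equation}\label{eq:infconv}
W(\rho_0,\rho_1)=\inf\ D_0(\rho_0,\rho_0')+W_1(\rho_0',\rho_0'')+D_{01}(\rho_0'',\rho_1'')+W_1(\rho_1'',\rho_1')+D_1(\rho_1',\rho_1).
\end{equation}
The infimum runs over nonnegative measures, and $D_i(\mu,\mu')=\int\varphi_i(\frac{\mathrm d\mu}{\mathrm d\lambda},\frac{\mathrm d\mu'}{\mathrm d\lambda})\dd\lambda$ for any $\lambda\gg\mu,\mu'$.

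\begin{proof}[Proof of Theorem~\ref{thm:transport}]
Let $G$ be the metric graph in which each edge is an interval of length $w$. It is a compact path metric space. Linear interpolation along the edges preserves the constraints in \eqref{eq:Weps}, because $B$ is convex. Hence $W^\varepsilon(\rho_0,\rho_1)$ is the discrepancy \eqref{eq:W} between $F_\sharp\rho_0$ and $F_\sharp\rho_1$ on $G$, and \eqref{eq:infconv} applies on both $\Omega$ and $G$.

Let $M=\rho_0(\Omega)+\rho_1(\Omega)$, write $|\mu|$ for the mass of $\mu$, and consider a competitor of finite cost $E$ on either space. If $|\rho_0'|>2|\rho_0|$, Jensen's inequality gives $E\geq\varphi_0(\frac12,1)|\rho_0'|$. The same argument applies to $\rho_1'$. The total transported mass thus satisfies $|\rho_0'|+|\rho_1'|\leq C(M+E)$. Jensen's inequality also shows that no $D_i$ increases when both arguments are pushed forward by the same map.

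Push a competitor on $\Omega$ forward by $F$. By Theorem~\ref{thm:grid} or~\ref{thm:manifold}, transport distances increase by at most $C\varepsilon$. Therefore
\[
W^\varepsilon\leq W+C\varepsilon(M+W).
\]

Conversely, push a competitor on $G$ to the nearest vertices, and regard it as a competitor on $\Omega$ between $F_\sharp\rho_0$ and $F_\sharp\rho_1$. Again distances increase by at most $C\varepsilon$. For $i=0,1$ and each $x\in V$ with $\rho_i(F^{-1}(x))>0$, spread the atom of $\rho_i'$ at $x$ over the cell $F^{-1}(x)$ in proportion to $\rho_i$. This gives a competitor between $\rho_0$ and $\rho_1$ with the same values of $D_0$ and $D_1$, and it moves mass by at most $C\varepsilon$. Hence
\[
W\leq W^\varepsilon+C\varepsilon(M+W^\varepsilon).
\]
The two inequalities imply the claim.
\end{proof}

\section{Conclusion}
The anisotropy of network discretizations of $W_1$ comes from periodic weights and is not forced by locality. With suitable aperiodic weights, the nearest-neighbour grid reproduces Euclidean distances up to a bounded number of pixels in every dimension, and local graphs do the same on every closed Riemannian manifold. One set of weights serves all data and all admissible Wasserstein-1-type models.

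The planar weights \eqref{eq:weights} can be inserted directly into a minimum cost flow solver, although we have not tested them numerically. The constants in Sections~\ref{sec:euclid} and~\ref{sec:manifold} are large, and a formula of similar simplicity for voxel grids would be useful. Our constructions also use arbitrary real weights in an essential way. They do not answer the question of Pach, Pollack, and Spencer for unweighted graphs.

\end{document}
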